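\documentclass[a4paper,reqno,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\swapnumbers
\newtheoremstyle{stm}{5pt}{5pt}{\itshape}{}{\scshape}{. ---}{.5em}{}
\newtheoremstyle{par}{5pt}{5pt}{\rmfamily}{}{\scshape}{. ---}{.5em}{}
\theoremstyle{stm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{par}
\newtheorem{Empty}[Theorem]{}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Scholium}[Theorem]{Scholium}

\newcommand{\R}{\mathbb{R}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\calB}{\mathscr{B}}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title[Besicovitch's $1/2$ problem]{On Besicovitch's $1/2$ problem in Ptolemaic and uniformly rotund spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

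\begin{abstract}
We show that a set of finite length in the plane, or in any Hilbert or CAT(0) space, is rectifiable if its lower density exceeds $27/40=0.675$ almost everywhere. The thresholds in the literature are $0.7$ in the plane, obtained with a computer, and $0.72655\ldots$ in higher dimensions. We also lower the latter in every uniformly rotund Banach space. The conjectured value $1/2$ is not reached.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The present paper is concerned with the lower density
\[
\Theta^1_*(E,x)=\liminf_{\rho\downarrow0}\frac{\calH^1(E\cap B(x,\rho))}{2\rho}
\]
of one dimensional sets $E$ in a complete metric space $X$. The guiding question is \emph{Besicovitch's $1/2$ problem}, which asks for the infimum $\sigma(X)$ of those $\sigma$ such that
\[
(\calB_\sigma)\begin{cases}
\text{every Borel set $E\subset X$ with $\calH^1(E)<\infty$ and}\\
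\text{$\Theta^1_*(E,x)>\sigma$ for $\calH^1$ almost every $x\in E$ is rectifiable.}
\end{cases}
\]

A.S. Besicovitch conjectured in 1928 that $\sigma(\R^2)=1/2$, \cite{B28}. He later proved $\sigma(\R^2)\leq3/4$, \cite{B38}, and an example of his, analyzed by D. Dickinson \cite{Dic}, gives $\sigma(\R^2)\geq1/2$. D. Preiss and J. Ti\v{s}er \cite{PT} obtained $\sigma(X)\leq0.73186\ldots$ for every $X$. Optimizing their argument leads to the positive root $\sigma_{PT}=0.72655\ldots$ of $8\sigma^3+4\sigma^2-3\sigma-3$. This was found by A. Schechter, and again by C. De Lellis, F. Glaudo, A. Massaccesi and D. Vittone, see \cite{DGMV}. The latter authors also gave a computer assisted proof that $\sigma(\R^2)\leq0.7$.\footnote{We recall an informal announcement of a computer assisted bound close to $0.693$, for which we cannot supply a reference. Our bound is below this one as well.} Under an additional flatness assumption the conjecture is a theorem of H. Farag \cite{Far}.

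Our main result, Theorem \ref{main}, is that
\[
\sigma(X)\leq\frac{27}{40}=0.675
\]
whenever $X$ satisfies Ptolemy's inequality. This covers the plane, every $\R^n$, Hilbert spaces and CAT(0) spaces. The proof can be checked by hand. The bound lies below $0.683$, a value that the finite dimensional problem solved in \cite{DGMV} is shown there to be unable to reach. We do not prove the conjecture itself.

The proof has a parallel in the work of Th. De Pauw, A. Lemenant and V. Millot \cite{DLM} on connected sets that almost minimize length. Such a set meets each small sphere centered on it at least twice, \cite[4.4]{DLM}. Its regularity is obtained by playing an upper bound on length against the \emph{excess of length} of a path that strays from its chord, \cite[5.2, 5.3]{DLM}. We adapt their height bound in Section \ref{s6}. Our main proof sets up a similar competition for a set that contains no curve at all. Paths are replaced by chains of disjoint balls, whose radii the density hypothesis converts into mass. Almost minimality is replaced by the fact that, at small scales, the measure of a set hardly exceeds its diameter.

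In Section \ref{s3} we recall how to obtain the upper bound. A purely unrectifiable set has gaps. Rescale a suitable gap to unit width. On one of its two sides, the mass within distance $R$ of the edge $o$ of the gap is at most $R+1/2$ for a range of $R$, while balls of radius $\rho\leq1$ have mass at least $2\sigma\rho$. We call this side a \emph{tip}, Theorem \ref{tips}. The reduction is due to Besicovitch and to Preiss and Ti\v{s}er, and the systematic use of disjoint balls follows \cite{DGMV}.

In Section \ref{s4} we study tips in arbitrary metric spaces. As in \cite{PT}, a tip contains two distant points $p,q$ in a ball $B(o,r_0)$. We then use the upper bound on mass to \emph{produce} further points. Balls of sufficient total radius cannot fit in $B(o,t)$, and it follows that the tip leaves this ball at points $p',q'$ with
\[
d(p,p')+d(q,q')\leq d(p,q)\,,
\]
Proposition \ref{exits}. This is our substitute for the two crossings of a sphere. On the other hand, a configuration of four balls shows that $p'$ and $q'$ cannot be far apart, since two separate branches carry too much mass, Proposition \ref{four}.

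Nothing so far prevents $p'=q'$. In Section \ref{s5} we bring in the excess of length. In a Ptolemaic space
\[
d(p,z)+d(z,q)\geq d(p,q)\,\frac{d(o,z)}{r_0}
\]
for every $z$, so that a path from $p$ to $q$ which reaches distance $t>r_0$ from $o$ is definitely longer than its chord. For the path through $p'$ and $q'$ the whole excess must come from $d(p',q')$. The two estimates of this distance turn out to be incompatible when $\sigma=27/40$. In Section \ref{s6} a softer form of the argument gives $\sigma(X)<\sigma_{PT}$ for every uniformly rotund Banach space, Theorem \ref{rotund}.

\section{Preliminaries}

\begin{Empty}[The ambient space $X$]
Throughout, $(X,d)$ is a complete metric space. Open and closed balls are written $U(x,\rho)$ and $B(x,\rho)$, so that $U(x,0)=\emptyset$, and $B(A,\rho)$ is the closed $\rho$-neighborhood of $A\subset X$. We put $a^+=\max\{a,0\}$. The further assumptions made in Sections \ref{s5} and \ref{s6} are unaffected when $d$ is multiplied by a positive constant.
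\end{Empty}

\begin{Empty}[Rectifiability]\label{rect}
A set is \emph{rectifiable} if $\calH^1$ almost all of it is covered by countably many Lipschitz images of subsets of $\R$. It is \emph{purely unrectifiable} if it meets each such image in an $\calH^1$ null set. A Borel set of finite measure which is not rectifiable contains a purely unrectifiable Borel set of positive measure: it suffices to remove a rectifiable Borel subset of maximal measure.
\end{Empty}

\begin{Empty}[Upper density]\label{upper}
Let $E$ be Borel with $\calH^1(E)<\infty$. For $\calH^1$ almost every $z\in E$ and every $\veps>0$ there is $\delta>0$ such that
\[
\calH^1(E\cap S)\leq(1+\veps)\diam S\quad\text{whenever $z\in S$ and $\diam S<\delta$}\,,
\]
see \cite[2.10.18]{Fed}.
\end{Empty}

\begin{Empty}[Covering by balls]\label{cover}
A family of closed balls with bounded radii has a disjoint subfamily $\{B(z_j,\rho_j)\}$ such that each member of the family lies in some $B(z_j,5\rho_j)$, see \cite[2.8.4, 2.8.5]{Fed}.
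\end{Empty}

\begin{Empty}[Ptolemaic spaces]
We call $X$ \emph{Ptolemaic} if
\[
d(x,y)\,d(z,o)\leq d(x,z)\,d(y,o)+d(y,z)\,d(x,o)
\]
for all $x,y,z,o\in X$. Hilbert spaces are Ptolemaic, and more generally so are CAT(0) spaces, see e.g. \cite{FLS}.
\end{Empty}

\begin{Empty}[Uniform rotundity]
A Banach space $X$ is \emph{uniformly rotund} if
\[
\delta_X(\veps)=\inf\left\{1-\tfrac12\|x+y\|:\|x\|\leq1,\ \|y\|\leq1,\ \|x-y\|\geq\veps\right\}
\]
is positive for each $0<\veps\leq2$.
\end{Empty}

\section{Existence of tips}\label{s3}

\begin{Empty}[Standing assumption on the ambient space]
Here $X$ is any complete metric space. The results of this section are a variant of the reduction in \cite{PT}. We prove them in the form that we need.
\end{Empty}

\begin{Empty}[Packings and tips]\label{deftip}
Let $C\subset X$ be compact, let $o\in C$, and write $|z|=d(o,z)$. A \emph{packing} is a finite family of balls $U(z_k,\rho_k)$ with $z_k\in C$, $|z_k|\leq2$ and $0\leq\rho_k\leq1$, such that
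\[
\rho_k+\rho_l\leq d(z_k,z_l)\quad\text{whenever $k\neq l$ and $\rho_k,\rho_l>0$}\,.
\]
Its \emph{size} is $\sum_k\rho_k$.

Let $1<\kappa\leq3/2$ and $1\leq t\leq2$, and let $\mu$ be a finite Borel measure carried by $C$. We say that $(C,o,\mu)$ is a \emph{$(\kappa,t)$ tip} if:
\begin{enumerate}
\item[(A)] $\mu(S)\leq\diam S$ for each Borel $S\subset C\cap B(o,1)$;
\item[(B)] $\mu(B(o,R))\leq R+1/2$ for each $t\leq R\leq t+1$;
\item[(C)] the union of each packing of size $\Pi\geq1/2$ has measure greater than $\kappa\Pi$.
\end{enumerate}
\end{Empty}

\begin{Proposition}[Gaps]\label{gap}
Assume that:
\begin{enumerate}
\item[(A)] $\nu$ is a finite Borel measure on $X$, $K\subset X$ is compact and purely unrectifiable, $\nu(K)>0$, $\veps_0>0$ and $\tau>0$;
\item[(B)] $\nu(S)\leq\diam S$ for each Borel set $S$ that meets $K$ and has $\diam S<\veps_0$;
\item[(C)] $\nu(U(z,\rho))\geq\rho$ for $z\in K$ and $0<\rho<\veps_0$.
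\end{enumerate}
Then there are a partition of $K$ into compact sets $K_1,K_2$ and points $x_i\in K_i$ such that
\[
g:=d(x_1,x_2)=\dist(K_1,K_2)<\veps_0/7\quad\text{and}\quad\nu(B(x_1,4g)\setminus K)\leq\tau g\,.
\]
\end{Proposition}

\begin{proof}
Since $K$ is closed, we can fix $0<\veps<\veps_0/7$ such that
\[
\Sigma:=40\,\tau^{-1}\nu(B(K,4\veps)\setminus K)<\min\{\veps_0,\nu(K)\}\,.
\]
Suppose that the conclusion fails. Consider all the balls $B(x_1,4g)$ arising from a partition of $K$ into two compact sets at distance $g=d(x_1,x_2)\leq\veps$. Apply \ref{cover} to get a disjoint subfamily $\{B(z_j,4g_j)\}$. Each of these balls has measure greater than $\tau g_j$ outside $K$. Hence the subfamily is countable, and the sets $D_j=K\cap B(z_j,20g_j)$ satisfy $\sum_j\diam D_j\leq\Sigma$.

For $0<\eta\leq\veps$, an \emph{$\eta$-chain} is a finite sequence in $K$ in which any two consecutive points are within distance $\eta$ or lie in a common $D_j$. Being joined by an $\eta$-chain is an equivalence relation. Its classes are open in $K$, hence compact and finite in number, and each $D_j$ lies in a single class. If $A\neq K$ is a class then $\dist(A,K\setminus A)>\veps$, for otherwise two points realizing this distance would lie in a common $D_j$. The classes are therefore independent of $\eta$.

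We claim that each class $A$ satisfies
\begin{equation}\label{diamA}
\diam A\leq\sum_{D_j\subset A}\diam D_j\,.
\end{equation}
Let $a,b\in A$ and join them by an $\eta$-chain $y_0,\ldots,y_n$ with $n$ minimal. Nonconsecutive points of the chain are more than $\eta$ apart and lie in no common $D_j$. Thus the balls $U(y_{2i},\eta/2)$ are disjoint, so that $n\eta\leq4\nu(X)$ by (C), and each $D_j$ serves for at most one step.

Embed $K$ isometrically in a Banach space, and let $\widehat D_j$ be the closed convex hull of $D_j$. The set $F=A\cup\bigcup_{D_j\subset A}\widehat D_j$ is closed because the diameters of the $\widehat D_j$ are summable. The polygon with vertices $y_0,\ldots,y_n$ has length at most $4\nu(X)+\Sigma$ and stays within $\eta$ of $F$. It also lies in the closed convex hull of $K$, which is compact. Letting $\eta\downarrow0$, the Arzel\`a--Ascoli theorem yields a Lipschitz path from $a$ to $b$ with image $\Gamma\subset F$. Since $K$ is purely unrectifiable, $\calH^1(\Gamma\cap A)=0$. The 1-Lipschitz function $z\mapsto\|z-a\|$ therefore maps $\bigcup_{D_j\subset A}\widehat D_j$ onto a set containing almost all of $[0,d(a,b)]$, and \eqref{diamA} follows.

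In particular $\diam A<\veps_0$. Applying (B) to each class and summing, we find $\nu(K)\leq\Sigma$, contrary to the choice of $\veps$.
\end{proof}

\begin{Theorem}[Existence of tips]\label{tips}
Assume that $1<\kappa\leq3/2$, $1\leq t\leq2$, and that $(\calB_{\kappa/2})$ fails in $X$. Then, after multiplication of its metric by a positive constant, $X$ contains a $(\kappa,t)$ tip.
\end{Theorem}

\begin{proof}
Let $E$ be a counterexample to $(\calB_{\kappa/2})$. For rational $\lambda>1$ and $\veps_0>0$ let $G_{\lambda,\veps_0}$ consist of those $z\in X$ such that
\begin{align*}
\calH^1(E\cap B(z,\rho))&\geq\lambda^2\kappa\rho&&\text{for $0<\rho<\veps_0$}\,,\\
\calH^1(E\cap S)&\leq\lambda\diam S&&\text{for $S\ni z$ with $\diam S<\veps_0$}\,.
\end{align*}
These sets are closed, and they cover almost all of $E$ by \ref{upper}. By \ref{rect} and inner regularity, one of them contains a compact purely unrectifiable $K\subset E$ of positive measure. Put $\nu(S)=\lambda^{-1}\calH^1(E\cap S)$. Then $\nu(U(z,\rho))\geq\lambda\kappa\rho$ for $z\in K$ and $0<\rho<\veps_0$. Apply \ref{gap} with $\tau=(\lambda-1)\kappa/3$, and divide both $d$ and $\nu$ by $g$, so that $g=1$ and $\veps_0>7$.

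Let $R_1,R_2\in[t,t+1]$. As $|R_1-R_2|\leq1$, the union of the disjoint sets $K_i\cap B(x_i,R_i)$ has diameter at most $R_1+R_2+1\leq7$. Hence
\[
\nu(K_1\cap B(x_1,R_1))+\nu(K_2\cap B(x_2,R_2))\leq R_1+R_2+1\,.
\]
Consequently there is an index $i$ such that $\nu(K_i\cap B(x_i,R))\leq R+1/2$ for all $R\in[t,t+1]$. Let $C=K_i$, $o=x_i$, and let $\mu$ be the restriction of $\nu$ to $C$. Then \ref{deftip}(A) and (B) hold. The balls of a packing are disjoint, miss $K\setminus C$, and lie in $B(x_1,4)$. If the size is $\Pi\geq1/2$, their union thus has $\mu$ measure at least $\lambda\kappa\Pi-\tau>\kappa\Pi$.
\end{proof}

\section{Tips in arbitrary metric spaces}\label{s4}

\begin{Empty}[Standing assumption on the ambient space]
Here $(C,o,\mu)$ is a $(\kappa,t)$ tip in an arbitrary metric space.
\end{Empty}

\begin{Scholium}\label{overflow}
Properties \ref{deftip}(B) and (C) enter only through the following immediate consequence. \emph{If $t\leq R\leq t+1$ and a packing has size $\Pi$ with $\kappa\Pi\geq R+1/2$, then one of its balls contains a point $z\in C$ with $|z|>R$.}
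\end{Scholium}

\begin{Proposition}[Two exits]\label{exits}
Assume that:
\begin{enumerate}
\item[(A)] $1/2\leq r_0\leq1$ and $r_0\leq\ell\leq\kappa r_0$;
\item[(B)] $r_0+\ell-1\leq t\leq\kappa\ell-1/2$.
\end{enumerate}
Then there are $p,q\in C$ such that, with $r=|p|$ and $s=|q|$:
\begin{enumerate}
\item[(C)] $0<s\leq r\leq r_0$ and $d(p,q)\geq\ell$;
\item[(D)] $(\kappa+1)s<(3-\kappa)r+1-(\kappa-1)\ell$;
\item[(E)] if $(\kappa+1)r\geq(3-\kappa)s+1-(\kappa-1)\ell$, there is $p''\in C$ with
\[
d(p,p'')\leq\tfrac12(\ell+r-s)\quad\text{and}\quad|p''|\geq t+\tfrac\kappa2(r+s-\ell)\,;
\]
\item[(F)] there are $p',q'\in C$ with
\[
|p'|\geq t\,,\quad|q'|\geq t\quad\text{and}\quad d(p,p')+d(q,q')\leq\ell\,.
\]
\end{enumerate}
\end{Proposition}

Any pair $(p',q')$ as in (F) will be called an \emph{exit pair}.

\begin{proof}
By \ref{deftip}(A) and (C), the set $C\cap U(o,r_0)$ has diameter greater than $\kappa r_0\geq\ell$. This gives $p,q$ with $s\leq r\leq r_0$ and $r+s\geq d(p,q)>\ell\geq r_0$, whence (C).

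Give $o,p,q$ the radii
\[
\rho_o=\tfrac12(r+s-\ell)\,,\qquad\rho_p=\tfrac12(\ell+r-s)\,,\qquad\rho_q=\tfrac12(\ell+s-r)\,.
\]
They are positive and their pairwise sums are $r$, $s$ and $\ell$, so they define a packing. Put $R=\frac\kappa2(r+s+\ell)-\frac12$. By (B),
\[
t+\tfrac\kappa2(r+s-\ell)\leq R\leq\tfrac32r_0+\tfrac34\ell-\tfrac12\leq r_0+\ell\leq t+1\,.
\]
By \ref{overflow}, one of the three balls contains some $z\in C$ with $|z|>R$. All three lie in $B(o,r+\rho_p)$. Thus $R<r+\rho_p$, which is (D). The hypothesis of (E) says that $s+\rho_q\leq R$. In that case the balls centered at $o$ and $q$ lie in $B(o,R)$, so $z\in U(p,\rho_p)$ and we take $p''=z$.

The set $H=C\cap\{z:|z|\geq t\}$ is compact, and we have just seen that it is not empty. The distances $h_p,h_q$ from $p,q$ to $H$ are at least $t-r_0\geq\ell-1$. If (F) were false then $h_p+h_q>\ell$, and therefore $\min\{h_p,1\}+\min\{h_q,1\}\geq\ell$. There would then be a packing of size $\ell$, made of two balls centered at $p$ and $q$, that misses $H$. This contradicts \ref{overflow} with $R=t$.
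\end{proof}

The next configuration has two branches issuing from $o$, one through $u$ and one through $v$ and $w$. The ball at $v$ allows both branches to end at the same distance from $o$, even when $|u|\neq|w|$.

\begin{Proposition}[Four balls]\label{four}
Let $\theta=1/(2\kappa-1)$ and $R_*=\theta/(1-\theta)$. Assume that:
\begin{enumerate}
\item[(A)] $\kappa\geq4/3$ and $t\leq R_*\leq t+1$;
\item[(B)] $u,v,w\in C$ and $|v|\leq|u|\leq|w|\leq|v|+1\leq2$;
\item[(C)] $|u|\geq1/2$ and $t\leq|u|+|w|-|v|\leq t+1$.
\end{enumerate}
Then at least one of the following holds:
\begin{enumerate}
\item[(D)] $d(u,w)<\theta(|u|+|w|+1)-(1+\theta)|v|$;
\item[(E)] $d(v,w)<R_*-|u|$;
\item[(F)] $d(u,v)<(1+\theta)|w|+\theta(1-|v|)-(2-\theta)|u|$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Abbreviate $m=|u|+|w|-|v|$ and define
\[
R=\tfrac{1+\theta}2\,m+\tfrac\theta2=\tfrac{1+\theta}2\,m+\tfrac{1-\theta}2\,R_*\in[t,t+1]\,.
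\]
Suppose that (D), (E) and (F) all fail. Since $d(v,w)\geq|w|-|v|$, the failure of (E) gives $d(v,w)\geq\theta(|w|-|v|)+(1-\theta)(R_*-|u|)$. In terms of $R$, we thus have
\begin{equation}\label{three}
\begin{aligned}
d(u,w)&\geq2R-|u|-|w|\,,\\
d(v,w)&\geq2R+|v|-2|u|-|w|\,,\\
d(u,v)&\geq2R+|v|-3|u|\,.
\end{aligned}
\end{equation}
Give $u,w,v,o$ the radii
\begin{gather*}
\rho_u=(R-|u|)^+\,,\qquad\rho_w=(R-|w|)^+\,,\\
\rho_v=\min\big\{|v|,(R+|v|-2|u|)^+\big\}\,,\qquad\rho_o=|v|-\rho_v\,.
\end{gather*}
None exceeds $1$, because $\theta\leq3/5$ and
\[
2(R-|u|)=(1+\theta)(|w|-|v|)+\theta-(1-\theta)|u|\leq\tfrac12+\tfrac52\theta\leq2\,.
\]
If $\rho_o>0$ then $\rho_o\leq2|u|-R\leq2|w|-R$. Together with $\rho_o+\rho_v=|v|$, this verifies the packing condition for the pairs involving $o$. If $\rho_v>0$ then $\rho_v\leq R+|v|-2|u|$, and \eqref{three} verifies it for the remaining pairs.

All four balls lie in $B(o,R)$. For the ball at $v$ this follows from $|v|\leq|u|$, and for the ball at $o$ from $\rho_o\leq1\leq R$. Yet the size $\Pi$ is at least $2R-m=\theta(m+1)$, and $\kappa\theta=(1+\theta)/2$, so that $\kappa\Pi\geq R+1/2$. This contradicts \ref{overflow}.
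\end{proof}

\section{The excess of length of an exit path and a rectifiability theorem}\label{s5}

\begin{Empty}[Standing assumption on the ambient space]
Here $X$ is a complete Ptolemaic space. Once a point $o\in X$ is given, we keep writing $|z|=d(o,z)$.
\end{Empty}

The following classical consequences of Ptolemy's inequality play the part that \cite[5.2]{DLM} plays for almost minimizing sets.

\begin{Proposition}[Excess of length]\label{excess}
For $p,q,z,p',q'\in X\setminus\{o\}$ one has
\begin{enumerate}
\item[(A)] $|q|\,d(p,z)+|p|\,d(q,z)\geq|z|\,d(p,q)$;
\item[(B)] $\displaystyle\frac{d(p',q')}{|p'|\,|q'|}\geq\frac{d(p,q)}{|p|\,|q|}-\frac{d(p,p')}{|p|\,|p'|}-\frac{d(q,q')}{|q|\,|q'|}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
(A) is Ptolemy's inequality. After division by $|p|\,|q|\,|z|$, it says that $(x,y)\mapsto d(x,y)/(|x|\,|y|)$ obeys the triangle inequality. Applying this along $p,p',q',q$ gives (B).
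\end{proof}

\begin{Theorem}[Rectifiability]\label{main}
Assume that:
\begin{enumerate}
\item[(A)] $X$ is a complete Ptolemaic space, for instance $\R^n$ or a Hilbert space;
\item[(B)] $E\subset X$ is Borel and $\calH^1(E)<\infty$;
\item[(C)] $\Theta^1_*(E,x)>27/40$ for $\calH^1$ almost every $x\in E$.
\end{enumerate}
Then $E$ is rectifiable.
\end{Theorem}

\begin{proof}
We fix the exact values
\[
\kappa=1.35\,,\qquad r_0=0.947\,,\qquad\ell=1.278\,,\qquad t=1.225\,,
\]
so that $\theta=10/17$ and $R_*=10/7$. Since $\kappa r_0=1.27845$, $\kappa\ell-1/2=1.2253$ and $r_0+\ell=t+1$, hypotheses \ref{exits}(A), (B) and \ref{four}(A) are met. We also record that
\begin{equation}\label{lt}
\ell t=1.56555\quad\text{and}\quad\ell t/r_0>1.653\,.
\end{equation}

Suppose that the theorem is false. By \ref{tips} there is a $(\kappa,t)$ tip $(C,o,\mu)$ in a rescaled copy of $X$. Let $p,q,r,s$ be as in \ref{exits}. Conclusion \ref{exits}(D) reads $2.35\,s<1.65\,r+0.5527$, whence
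\begin{equation}\label{sbound}
s<0.901\,.
\end{equation}
With an exit pair $(p',q')$ we associate the numbers
\[
P=|p'|\,,\qquad Q=|q'|\,,\qquad\alpha=d(p,p')\,,\qquad\beta=d(q,q')\,.
\]
As $\alpha\geq t-r$, $\beta\geq t-s$ and $\alpha+\beta\leq\ell$, we have
\begin{equation}\label{ab}
\alpha\leq\ell-t+s<0.954\quad\text{and}\quad\beta\leq\ell-t+r\leq1\,.
\end{equation}
The first two claims show that $P$ and $Q$ are close to $t$ for every exit pair. The last two produce an exit pair for which this is not so.

\medskip
\noindent{\sc Claim \#1.} \emph{Every exit pair satisfies}
\[
\Phi:=\frac{\ell PQ}{rs}-\frac{\alpha Q}r-\frac{\beta P}s-\theta(P+Q+1)+(1+\theta)s<0\,.
\]

If $P\geq Q$ let $(v,w,v',u)=(p,p',q,q')$, and otherwise let $(v,w,v',u)=(q,q',p,p')$. Put $\delta=d(v,w)\leq1$, so that $d(u,v')\leq\ell-\delta$. Then
\[
1.503=2t-r_0\leq|u|+|w|-|v|\leq|u|+\delta\leq r_0+\ell=t+1\,.
\]
Thus \ref{four} applies, and \ref{four}(E) fails since $1.503>R_*$.

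Next, \ref{excess}(A) with $z=u$ gives $d(u,v)\geq\ell|u|/r_0-\ell+\delta$. As $|w|\leq|v|+\delta$, the left side of \ref{four}(F) minus its right side is at least
\[
\Big(\frac\ell{r_0}+2-\theta\Big)t-\ell-\theta-(|v|+\theta\delta)>1.516-(|v|+\theta\delta)\,.
\]
By \eqref{sbound} and \eqref{ab},
\[
|v|+\theta\delta\leq\max\{0.947+0.954\,\theta,\ 0.901+\theta\}<1.51\,.
\]
So \ref{four}(F) fails as well. Hence \ref{four}(D) holds, and since $|v|\geq s$,
\[
d(p',q')<\theta(P+Q+1)-(1+\theta)s\,.
\]
Comparison with \ref{excess}(B) proves the claim.\hfill$\blacksquare$

\medskip
\noindent{\sc Claim \#2.} \emph{One has $r>0.9$. Moreover every exit pair satisfies $(P-t)A<0.14$ and $(Q-t)B<0.14$, where}
\[
A=\frac1s\Big(\frac{\ell t}r-\beta\Big)-\theta\,,\qquad B=\frac1r\Big(\frac{\ell t}s-\alpha\Big)-\theta\,.
\]

By \eqref{lt} and \eqref{ab}, both $A$ and $B$ exceed $0.653-\theta>0$. Expanding $\Phi$ about $P=Q=t$ gives
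\begin{equation}\label{expand}
0>\Phi=\Phi_0+(P-t)A+(Q-t)B+\frac\ell{rs}(P-t)(Q-t)\,,
\end{equation}
where the last three terms are nonnegative and
\[
\Phi_0=\frac tr\Big(\frac{\ell t}s-\alpha\Big)-\frac{\beta t}s-\theta(2t+1)+(1+\theta)s\,.
\]
Let $r\leq\bar r\leq r_0$. The value of $\Phi_0$ does not increase if we replace $r$ by $\bar r$ and then $\alpha$ by $\ell-\beta$. The resulting expression is nonincreasing in $\beta$, because $s\leq\bar r$. By \eqref{ab} we may therefore replace $\beta$ by $\ell-t+\bar r$. Applying the inequality of arithmetic and geometric means to the two terms that contain $s$, we obtain
\[
\Phi_0\geq\psi(\bar r):=2\sqrt{(1+\theta)\,t\,\Big(\frac{\ell t}{\bar r}-\ell+t-\bar r\Big)}-\frac{t(t-\bar r)}{\bar r}-\theta(2t+1)\,.
\]
The radicand exceeds $1.5302>1.237^2$ when $\bar r=0.9$, and $1.2704>1.127^2$ when $\bar r=r_0$. Thus
\begin{align*}
\psi(0.9)&>2.474-0.4424-2.0295>0\,,\\
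\psi(r_0)&>2.254-0.3597-2.0295>-0.14\,.
\end{align*}
An exit pair exists by \ref{exits}(F), so the first inequality and \eqref{expand} exclude $r\leq0.9$. The second inequality and \eqref{expand} give the rest of the claim.\hfill$\blacksquare$

\medskip
\noindent{\sc Claim \#3.} \emph{No exit pair has $\beta>\frac12(\ell+s-r)$.}

Consider such a pair. We apply \ref{four} to $(u,v,w)=(p,q,q')$, which is allowed because $s\leq r\leq Q\leq s+1$, $r>0.9$ and $t\leq r+Q-s\leq r+1$.

By \ref{excess}(A) with $z=q'$ and by \eqref{ab}, we have $d(p,q')\geq(\ell Q-r_0)/s$. Therefore
\[
d(p,q')+(1+\theta)s\geq2\sqrt{(1+\theta)(\ell Q-r_0)}\geq\theta(r_0+Q+1)\,.
\]
The last inequality holds for $t\leq Q\leq2$ by concavity: its two sides are separated by $1.9$ when $Q=t$, and by $3$ when $Q=2$. Thus \ref{four}(D) fails.

Since $\beta\geq Q-s\geq t-s$, our assumption gives $3\beta>\ell-r+t$. Hence
\[
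\beta+r>\tfrac13(\ell+t+1.8)>1.43>R_*\,,
\]
and \ref{four}(E) fails too. So \ref{four}(F) holds. As $d(p,q)\geq\ell$ and $r>0.9$, it yields
\[
Q>\frac{17\ell-10+24r+10s}{27}>t+0.37\,s\,.
\]
In particular $\alpha\leq\ell-(Q-s)<0.053+0.63\,s<0.621$, so that $s\alpha<0.56$. Also $\theta s<0.53$. Consequently
\[
(Q-t)B>0.37\Big(\frac{\ell t-s\alpha}r-\theta s\Big)>0.37\,(1-0.53)>0.14\,,
\]
contrary to {\sc Claim \#2}.\hfill$\blacksquare$

\medskip
\noindent{\sc Claim \#4.} \emph{No exit pair has $\beta\leq\frac12(\ell+s-r)$.}

Consider such a pair $(p',q')$. From $t\leq s+\beta$ we get $3s\geq2t-\ell+r>2.07$, so that $0.69<s<0.901$. The hypothesis of \ref{exits}(E) is satisfied, since
\[
2.35\,r>2.1>1.65\,s+0.5527\,.
\]
Let $p''$ be the point it provides. Then $d(p,p'')+\beta\leq\ell$, so $(p'',q')$ is again an exit pair. For this new pair,
\[
P-t\geq\tfrac\kappa2(r+s-\ell)>0.675\,(s-0.378)\,.
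\]
Since $\beta\leq\ell/2=0.639$, \eqref{lt} gives $A>1.014/s-0.589$. Hence
\[
(P-t)A>0.675\,(s-0.378)\Big(\frac{1.014}s-0.589\Big)\,.
\]
The right side is a concave function of $s>0$, and it exceeds $0.18$ at both $s=0.69$ and $s=0.901$. Once more this contradicts {\sc Claim \#2}.\hfill$\blacksquare$

\medskip
By {\sc Claims \#3} and {\sc \#4} there is no exit pair. This contradicts \ref{exits}(F) and proves the theorem.
\end{proof}

\begin{Remark}
We add two observations on the scope of the proof.
\begin{enumerate}
\item[(A)] The hierarchy of finite dimensional problems in \cite{DGMV} gains points by applying the diameter bound to more and more balls of radius $1$. Here the diameter bound \ref{deftip}(A) is applied to a single ball, of radius $r_0<1$. All further points come from \ref{overflow}.
\item[(B)] Sharper estimates within this scheme cannot yield the conjecture. The excess of length is of use only when $t>r_0$. Together with \ref{exits}(A) and (B), this forces $2\kappa^2-\kappa-2>0$, that is $\kappa/2>0.640\ldots$
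\end{enumerate}
\end{Remark}

\section{Application to uniformly rotund spaces}\label{s6}

\begin{Empty}[Standing assumption on the ambient space]
Here $X$ is a uniformly rotund Banach space, for instance a Lebesgue space of exponent strictly between $1$ and $\infty$. For $x\neq0$ we write $\hat x=x/\|x\|$.
\end{Empty}

\begin{Empty}[Height bound]\label{height}
A path from $0$ to $y$ through $x$ with a small excess of length is nearly straight. Precisely, for nonzero $x,y\in X$ and $0<\veps\leq2$,
\[
\|x\|+\|y-x\|-\|y\|<2\|x\|\,\delta_X(\veps)\quad\text{implies}\quad\|\hat x-\hat y\|<\veps\,.
\]
This angular counterpart of \cite[5.2]{DLM} goes back to J.A. Clarkson \cite{Cla}. To prove it, take a linear form $f$ of norm $1$ with $f(y)=\|y\|$. Then
\[
f(x)\geq\|y\|-\|y-x\|>(1-2\delta_X(\veps))\|x\|\,,
\]
so that $\frac12\|\hat x+\hat y\|>1-\delta_X(\veps)$.
\end{Empty}

\begin{Theorem}\label{rotund}
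For every uniformly rotund Banach space $X$ there is $c>0$, depending only on $\delta_X(1/4)$, such that $\sigma(X)\leq\sigma_{PT}-c$.
\end{Theorem}

\begin{proof}
The function
\[
\omega(\kappa)=\frac{6+3\kappa-2\kappa^2-2\kappa^3}{\kappa+1}
\]
vanishes at $2\sigma_{PT}=1.4531\ldots$ Choose $1.45\leq\kappa<2\sigma_{PT}$ with $\omega(\kappa)<\min\{\delta_X(1/4),0.1\}$. Put $r_0=1$, $\ell=\kappa$ and $t=\kappa^2-1/2$, so that $1.6<t<1.62$. We show that $(\calB_{\kappa/2})$ holds.

If not, \ref{tips} provides a $(\kappa,t)$ tip, and after a translation $o=0$. Let $p,q$ and an exit pair $(p',q')$ be given by \ref{exits}. By \ref{exits}(D), $s<(4-\kappa^2)/(\kappa+1)$. The four nonnegative numbers
\[
r+\|p'-p\|-\|p'\|\,,\qquad s+\|q'-q\|-\|q'\|\,,\qquad\|p'\|-t\,,\qquad\|q'\|-t
\]
have sum at most
\[
r+s+\ell-2t\leq1+\frac{4-\kappa^2}{\kappa+1}+\kappa-(2\kappa^2-1)=\omega(\kappa)\,.
\]
In particular $r+s\geq2t-\ell>1.75$, and so $s>0.75$. It follows from \ref{height} that $\|\hat p-\hat p'\|<1/4$ and $\|\hat q-\hat q'\|<1/4$. On the other hand,
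\[
\|\hat p-\hat q\|\geq\|p-r\hat q\|\geq\ell-(r-s)>1.2\,.
\]
Hence $\|\hat p'-\hat q'\|>0.7$, and $\|p'-q'\|\geq0.7\,t-\omega(\kappa)>1$.

The balls $U(0,1)$, $U(p',1/2)$ and $U(q',1/2)$ therefore form a packing of size $2$. They lie in $B(0,R)$ with $R=t+0.6$, whereas $2\kappa\geq2.9>R+1/2$. This contradicts \ref{overflow}.
\end{proof}

\end{document}
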